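# Dynamical mean-field theory gives the exact free energy of the Hubbard model on random graphs of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of the Fermi–Hubbard model on a random graph of diverging degree converges, and that the limit is the lowest free energy among the causal solutions of the dynamical mean-field equations. This holds at every temperature, interaction and chemical potential, with no assumption of symmetry or uniqueness. One inequality uses the auxiliary-fermion method that He introduced for the SYK model. The other uses a real-time process that realizes any given solution, together with the second law of thermodynamics.

## 1. Introduction

The Hubbard model on a graph of mean degree $d$ is
$$
H^{\rm Hub}=-\frac{t_*}{\sqrt d}\sum_{\text{edges }ij}\sum_{\sigma}(c^*_{i\sigma}c_{j\sigma}+c^*_{j\sigma}c_{i\sigma})+\sum_i(Un_{i\uparrow}n_{i\downarrow}-\mu n_i).
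$$
Following Metzner and Vollhardt [1], Georges and Kotliar [2] argued that as $d\to\infty$ it reduces to one site coupled to a self-consistent free-fermion bath. This is dynamical mean-field theory (DMFT) [3]. Its standard form is the one for the Bethe lattice. Since a finite tree is mostly boundary, the corresponding finite models are random graphs, or the complete graph with random hopping.

The derivations in [1–3] work order by order in formal expansions, and I know of no proof at general temperature and coupling. There is also a selection problem. The equations are found to have several solutions, for instance near the Mott transition, and one chooses the solution of lowest free energy. This rule needs proof, because the DMFT functionals are known to be stationary but not extremal [4, 5].

The closest rigorous results are the following.

- Lindsey [6] and Cancès–Kirsch–Perrin-Roussel [7] study the DMFT equations themselves. The latter prove that solutions exist for an approximate impurity solver. These works do not derive the equations from the lattice model.
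- For the SYK model, Gamarnik–Pernice–Schmidhuber–Zlokapa [8] found the free energy at high temperature, and He [9] found it at all temperatures. Schmidhuber–Zlokapa [10] then developed a quantitative cavity method. In that model the self-consistency equation has a unique physical solution, so there is nothing to select.

We prove both the reduction and the selection rule.

### Setting

We absorb $\beta$ into the Hamiltonian. Each site $i\le N$ carries an even number $m$ of Majorana operators, with $\{\psi_i^a,\psi_j^b\}=2\delta_{ij}\delta_{ab}$. Let $h$ be any even Hermitian one-site operator. Let $J_1,J_2,\dots$ be finitely many real $m\times m$ matrices, each symmetric or antisymmetric, with $J_1$ invertible. Put
$$
H_N=\sum_i h_i+\sum_{i<j}\sum_\alpha T_{ij}^\alpha V_{ij}^\alpha,\qquad V^\alpha_{ij}=\mathrm i\sum_{a,b}J_\alpha^{ab}\psi_i^a\psi_j^b,\qquad \Xi X=\sum_\alpha J_\alpha XJ_\alpha^{\mathsf T}.
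$$

The cone $\mathcal C$ of *causal functions* consists of
$$
K(w)=\int_{\mathbb R}\frac{e^{-\omega w}}{1+e^{-\omega}}\,\sigma_K(d\omega),\qquad 0\le\operatorname{Re}w\le1,
$$
where $\sigma_K$ is a finite positive semidefinite $m\times m$ matrix measure with $\sigma_K(-d\omega)=\sigma_K(d\omega)^{\mathsf T}$. We write $\mathcal C_1$ for the scalar version and $\|\cdot\|$ for the supremum norm on $[0,1]$. As a kernel, $K(\tau,\tau')$ means $K(\tau-\tau')$ if $\tau$ comes after $\tau'$, and $-K(\tau'-\tau)^{\mathsf T}$ otherwise. For $\mathcal C_1$ we omit the minus sign.

Let $\psi^a(\tau)=e^{\tau h}\psi^ae^{-\tau h}$ and let $\mathcal T$ be fermionic time ordering. Define
$$
\langle P\rangle_0=\operatorname{Tr}(e^{-h}\,\mathcal TP),\qquad g^{ab}(\tau,\tau')=\psi^a(\tau)\psi^b(\tau'),\qquad (X,Y)=\frac12\iint X\cdot Y,
$$
where $X\cdot Y=\sum_{a,b}X^{ab}Y^{ab}$ and the integral is over $[0,1]^2$. The impurity model with hybridization $K\in\mathcal C$ is given by the convergent series
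$$
Z_{\rm imp}(K)=\langle e^{(K,g)}\rangle_0,\qquad \langle P\rangle_K=\frac{\langle Pe^{(K,g)}\rangle_0}{Z_{\rm imp}(K)},\qquad G[K](\tau)=\langle g(\tau,0)\rangle_K .
$$
A *DMFT solution* is a $G\in\mathcal C$ with $G=G[\Xi G]$. Its pressure is
$$
\mathcal S(G)=\log Z_{\rm imp}(\Xi G)-\tfrac12(\Xi G,G).
$$

### Results

**Theorem 1.** *Let the real vectors $T_{ij}=(T_{ij}^\alpha)_\alpha$, $i<j$, be independent and centered, with covariance $I/N$ and $\sum_{i<j}\mathbb E|T_{ij}|^3=o(N)$. Then DMFT solutions exist, and*
$$
\frac1N\log\operatorname{Tr}e^{-H_N}\longrightarrow\max\{\mathcal S(G):G\text{ is a DMFT solution}\}\quad\text{in }L^2 .
$$
*Let $O$ be an even Hermitian one-site operator. If $\langle O\rangle_{\Xi G}$ has the same value for all maximizers $G$, then the Gibbs expectation of $N^{-1}\sum_iO_i$ converges to that value in probability.*

For the Hubbard model take $m=4$, $c_\uparrow=(\psi^1+\mathrm i\psi^2)/2$, $c_\downarrow=(\psi^3+\mathrm i\psi^4)/2$, and
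$$
h=\beta(Un_\uparrow n_\downarrow-\mu n),\qquad J_1=J=-\frac{\beta t_*}2\begin{pmatrix}0&1\\-1&0\end{pmatrix}^{\oplus2}.
$$
For spin-symmetric, number-conserving solutions, the equation is the familiar $\Delta=t_*^2\mathsf G$, with $\mathsf G(\tau)=\langle c(\tau)c^*\rangle$. In physical units,
$$
-\mathcal S/\beta=\Omega_{\rm imp}+t_*^2\int_0^\beta\mathsf G(\tau)\mathsf G(\beta-\tau)\,d\tau .
$$
Magnetic and superconducting solutions also compete in the maximum.

**Corollary 2.** *Let $\beta>0$, $t_*\ne0$ and $U,\mu\in\mathbb R$. Consider the Erdős–Rényi graph with edge probability $d/N$, where $d=o(N)$ and $d\to\infty$ arbitrarily slowly. Then, in probability,*
$$
-\frac1{\beta N}\log\operatorname{Tr}e^{-\beta H^{\rm Hub}}\longrightarrow\min\{-\mathcal S(G)/\beta: G\text{ is a DMFT solution}\}.
$$
*The ground-state energy per site converges to the $\beta\to\infty$ limit of the right side. The same holds on the random bipartite graph, with the two-sublattice DMFT equations.*

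We do not treat the hypercubic lattice. We also do not claim convergence of the Green function of $H_N$ itself.

### Method

The key idea of [9] is to couple each site weakly to auxiliary fermions. Time-dependent correlations then become expectations of ordinary extensive observables, which concentrate by convexity. Section 3 combines this idea with the Aizenman–Sims–Starr scheme [11] to bound the pressure above by $\mathcal S(G)$ for *some* solution.

Sections 4 and 5 bound the pressure below by $\mathcal S(G)$ for *every* solution. We start from independent impurities, and switch the baths off and the hopping on so that each site always feels the same total hybridization. Real-time evolution is causal, so the system cannot jump to another solution. The second law then gives the bound.

Constants $c$ may change from line to line and never depend on $N$.

## 2. Gaussian baths

**The cone.** The symmetry of $\sigma_K$ is equivalent to $K(1-w)=K(w)^{\mathsf T}$. Hence $\Xi\mathcal C\subset\mathcal C$, and convolving measures gives $\mathcal C_1\mathcal C\subset\mathcal C$. The identity
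$$
K(0)+K(1)-K(\tau)-K(1-\tau)=\int\Big(1-\frac{\cosh\omega(\frac12-\tau)}{\cosh(\omega/2)}\Big)\sigma_K(d\omega)
$$
shows that the measures of a norm-convergent sequence in $\mathcal C$ are tight. Thus $\mathcal C$ is closed, the measures converge weakly, and the functions converge locally uniformly on the closed strip. Elements with finitely supported measures are dense.

**Contours.** Let $\Gamma$ run from $\mathrm it_0$ to $\mathrm it_1$ (the forward branch), back to $\mathrm it_0$ (the backward branch), and then to $1+\mathrm it_0$ (the thermal branch). The *time* of $w\in\Gamma$ is $t=\operatorname{Im}w$. The definitions of Section 1 carry over, with ordering along $\Gamma$ and integration against $dw\,dw'$. The case $t_0=t_1=0$ is $\Gamma=[0,1]$.

On $N$ sites, define $\langle\cdot\rangle_0$ using $\sum_ih_i$. The entries of the $g_i$ commute under $\mathcal T$, and the expectation of a product of them factorizes over sites. A *monomial* is a product of factors $\psi_i^a(w)$. Hölder's inequality bounds its expectation by $(\operatorname{Tr}e^{-h})^N$. So for an integrable matrix kernel $A$ and scalar kernel $B$, the series
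$$
\mathcal Z(P)=\Big\langle P\exp\Big[\sum_i(A,g_i)+\frac1N\sum_{i<j}(B\,\Xi g_j,g_i)\Big]\Big\rangle_0\tag{1}
$$
converges absolutely and is continuous in $A,B\in L^1(\Gamma^2)$. The bond term is symmetric in $i,j$ because $J_\alpha^{\mathsf T}=\pm J_\alpha$. Put $\langle P\rangle_{A,B}=\mathcal Z(P)/\mathcal Z(1)$.

**Baths.** A finite bath consists of fermion modes $b_k$ with Hamiltonian $\sum_k e_kb_k^*b_k$ and fields $\chi^a=\sum_k(\overline{\lambda_k^a}\,b_k+\lambda_k^ab_k^*)$. The couplings $\lambda_k$ are constant on the thermal branch. On the other two branches they are the same piecewise continuous function of time. For $w$ after $w'$, the free thermal covariance $\langle\mathcal T\chi^a(w)\chi^b(w')\rangle$ is
$$
A^{ab}(w,w')=\sum_k\Big[\overline{\lambda_k^a(w)}\lambda_k^b(w')\frac{e^{-e_k(w-w')}}{1+e^{-e_k}}+\lambda_k^a(w)\overline{\lambda_k^b(w')}\frac{e^{e_k(w-w')}}{1+e^{e_k}}\Big].\tag{2}
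$$
We couple each site to its own copy of the bath by $\mathrm i\sum_a\psi_i^a\chi_i^a$.

We also replace each $T_{ij}^\alpha$ by an independent copy of $(Nn)^{-1/2}\sum_{l\le n}\phi_l$. Here the $\phi_l$ are independent copies of a scalar field of the same form, built from commuting two-level systems. Their covariance $B$ is the scalar case of (2). As $n\to\infty$, the ordered moments of $n^{-1/2}\sum_l\phi_l$ converge to those given by Wick's rule. The odd moments vanish, and those of order $2k$ are bounded by $(2k-1)!!\sup\|\phi_1\|^{2k}$.

Let $H(w)$ be the resulting Hamiltonian. Expand $\operatorname{Tr}\mathcal T[P\exp(-\int_\Gamma H(w)dw)]$ in the couplings and divide by the partition function of the free modes. By Wick's theorem and dominated convergence, the result tends to (1) as $n\to\infty$.

We call such pairs $(A,B)$, and their uniform limits, *physical*. Constant couplings give every pair $(K,D)\in\mathcal C\times\mathcal C_1$, and we then write $\mathcal Z(1)=Z_N(K,D)$. For Gaussian $T$, Wick's rule gives $\mathbb E\operatorname{Tr}e^{-H_N}=Z_N(0,1)$.

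**Lemma 3.**

*(a) For a physical pair, $\mathcal Z(1)$ is positive and depends only on the thermal branch. For every monomial, $|\langle P\rangle_{A,B}|\le1$.*

*(b) For $(K,D)\in\mathcal C\times\mathcal C_1$, the kernel $\langle g_i\rangle_{K,D}$ is that of an element of $\mathcal C$ independent of $\Gamma$. For two such pairs,*
$$
|\log Z_N(K,D)-\log Z_N(K',D')|\le cN(\|K-K'\|+\|D-D'\|).\tag{3}
$$

*(c) On $\Gamma=[0,1]$, the function $\langle\prod_{l\le k}g_l(\tau_l,\tau_l')\rangle_{K,1}$ is $c(1+\|K\|)$-Lipschitz in each variable, apart from jumps at $\tau_l=\tau_l'$. Also*
$$
\|G[K]-G[K']\|_{C^1}\le c(1+\|K\|)\|K-K'\|.\tag{4}
$$

*(d) Suppose the couplings are $C^1$ on $[t_0,t_1]$. Suppose that on the thermal branch each mode is either decoupled or has its coupling at $t_0$. Let $Z_{\rm in}=\mathcal Z(1)$, and let $Z_{\rm fin}$ be the value of $Z_N$ for the couplings frozen at $t_1$. Then*
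$$
\log\frac{Z_{\rm fin}}{Z_{\rm in}}\ge\int_{t_0}^{t_1}\!dt\int_\Gamma dw'\Big[\sum_i\dot A\cdot\langle g_i\rangle_{A,B}+\frac1N\sum_{i<j}\dot B\,\langle\Xi g_j\cdot g_i\rangle_{A,B}\Big](\mathrm it,w').\tag{5}
$$
*Here $\mathrm it$ is on the forward branch, and the dot differentiates only the coupling at the first argument of (2). The inequality persists under limits in which all the kernels involved converge uniformly.*

*Proof.* By continuity of the series it suffices to treat finite systems.

(a) The real-time factors are unitary, and they cancel when $P=1$. Hölder's inequality gives the bound. The Peierls–Bogoliubov inequality gives $\mathcal Z(1)\ge(\operatorname{Tr}e^{-h})^N$.

(b) The first claim is the spectral representation of an equilibrium two-point function. For (3), differentiate along the segment joining the two pairs and use (a).

(c) Differentiating $\psi_i^a(\tau)$ inserts $[H,\psi_i^a](\tau)$. Contracting the Gaussian field in this commutator replaces it by
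$$
[h_i,\psi_i^a](\tau)+2\sum_b\int_0^1\Big(K+\frac1N\sum_{j\ne i}\Xi g_j\Big)^{ab}(\tau,\tau')\,\psi_i^b(\tau')\,d\tau'.
$$
Now use (a). There is no jump when times at different sites cross, because those operators anticommute. For (4), take $N=1$. Differentiation along a segment shows that the expectation of any monomial is $c$-Lipschitz in $K$. Apply this to $G[K]$ and to the displayed expression for its derivative.

(d) Start in the Gibbs state of the thermal branch and evolve unitarily. Switching on a decoupled mode at $t_0$ costs no energy, since its coupling term has mean zero. Entropy is conserved, so the Gibbs variational principle gives $\log(Z_{\rm fin}/Z_{\rm in})\ge-\int\langle\dot H(t)\rangle dt$. Contracting the field in $\dot H$ with the exponent gives (5). ∎

## 3. The upper bound

**Proposition 4.** *Some DMFT solution $G$ satisfies $\mathcal S(G)\ge p^*:=\limsup_N N^{-1}\log Z_N(0,1)$.*

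*Proof.* Take $T$ Gaussian and $\Gamma=[0,1]$.

**Step 1: auxiliary fermions.** Fix $n$. Attach to site $i$ fermion modes $b_{ie}^p$ of energy $e$, for $e=0,\dots,n$ and $p=1,\dots,m$. Add the coupling
$$
N\sum_{e,a,p}\Lambda_e^{ap}Y_e^{ap}+\text{h.c.},\qquad Y_e^{ap}=\frac1N\sum_i\psi_i^ab_{ie}^p .
$$
Let the real coordinates of $\Lambda$ range over the cube of side $1/(2mn)$ centered at $\Lambda_e=I/n$, and let $\operatorname{Av}$ be the average over this cube. Then $\|\Lambda_e^{-1}\|\le2n$, and the bath kernel $x\in\mathcal C$ satisfies $\|x\|\le c/n$. Abbreviate $Z_N=Z_N(x,1)$ and $\langle\cdot\rangle_N=\langle\cdot\rangle_{x,1}$.

Let $H$ be the enlarged Hamiltonian and $\varrho=e^{-H}/\mathbb E\operatorname{Tr}e^{-H}$. Use the norms $\|X\|_q=(\mathbb E\operatorname{Tr}|X|^q)^{1/q}$, and write $\tilde X=X-\langle X\rangle_N$. For a real coordinate $\lambda$ of $\Lambda$ we have $\partial_\lambda H=NW$, where $W$ is $Y+Y^*$ or $\mathrm i(Y-Y^*)$. Hence $|\partial_\lambda\log Z_N|\le2N$, and
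$$
\partial_\lambda^2\log Z_N=N^2\int_0^1\mathbb E\operatorname{Tr}(\varrho^{1-\tau}\tilde W\varrho^\tau\tilde W)\,d\tau\ge N^2\|\varrho^{1/4}\tilde W\varrho^{1/4}\|_2^2,
$$
because the integrand is convex and symmetric about $1/2$. Integrating in $\lambda$ gives
$$
\operatorname{Av}\mathcal V_N\le c_n/N,\qquad \mathcal V_N:=\max_Y\|\varrho^{1/4}\tilde Y\varrho^{1/4}\|_2^2.\tag{6}
$$

**Step 2: choice of $N$ and $\Lambda$.** Add a site $0$. Let $\langle\!\langle\cdot\rangle\!\rangle$ be the product of $\langle\cdot\rangle_0$ on that site with $\langle\cdot\rangle_N$. From (1),
$$
\frac{Z_{N+1}}{Z_N}\langle P\rangle_{N+1}=\Big\langle\!\!\Big\langle P\exp\Big[(x,g_0)+\sum_{j=1}^N\frac{(\Xi g_j,g_0)}{N+1}-\sum_{1\le i<j\le N}\frac{(\Xi g_j,g_i)}{N(N+1)}\Big]\Big\rangle\!\!\Big\rangle.\tag{7}
$$
For a monomial $P$, Lemma 3(a) bounds the term of order $k$ by $c^{k+1}/k!$. In particular $\Delta_N:=\log(Z_{N+1}/Z_N)\le c$.

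By (3) and telescoping, $\operatorname{Av}\Delta_N\ge p^*-c/n$ for infinitely many $N$. By (6), the fraction of the cube on which $\mathcal V_N>N^{-1/2}$ tends to zero. So for each $n$ we can choose $N\ge e^n$ and $\Lambda$ such that
$$
\Delta_N\ge p^*-c/n,\qquad \mathcal V_N\le N^{-1/2}.\tag{8}
$$
Let $n\to\infty$ with these choices. By Lemma 3(c), we may pass to a subsequence along which $\langle\prod_{l\le k}g_l\rangle_N$ converges uniformly for every $k$. Call the limit $M_k$. Then $M_1$ is the kernel of some $G\in\mathcal C$.

**Step 3: $M_k=G^{\otimes k}$.** Fix distinct $\tau_1,\dots,\tau_k\in(0,1)$. Choose $0<\gamma\le1/4$ smaller than half their minimal cyclic spacing. Complex interpolation between the operator norm and the $2$-norm gives
$$
\|\varrho^\gamma\tilde Y\varrho^\gamma\|_{1/(2\gamma)}\le2\,\mathcal V_N^{2\gamma}\le2N^{-\gamma}.
$$
Let $Y_l=Y_{e_l}^{a_lp_l}$, evolved in imaginary time by $H$. Replace one factor at a time by its mean and apply Hölder's inequality. This gives
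$$
\Big\langle\mathcal T\prod_lY_l(\tau_l)\Big\rangle_N=\prod_l\langle Y_l\rangle_N+O(kN^{-\gamma}).\tag{9}
$$

Now expand the site sums on the left. Terms with a repeated site contribute $O(k^2/N)$. In the other terms, Wick's theorem contracts each $b$ with a coupling term at its own site. The contraction is
$$
\pi_e(\tau,\tau')=\operatorname{sgn}(\tau-\tau')\,\frac{\exp(-e\{\tau-\tau'\})}{1+\exp(-e)},
$$
where $\{\cdot\}$ is the fractional part. By site symmetry, the left side of (9) is therefore
$$
(-1)^k\sum_{a'}\int\prod_l\Big[\overline{\Lambda_{e_l}^{a'_lp_l}}\,\pi_{e_l}(\tau_l,\tau_l')\Big]\Big\langle\prod_lg_l^{a_la_l'}(\tau_l,\tau_l')\Big\rangle_Nd\tau'+O(k^2/N).
$$
For $k=1$ this formula is exact. Inverting the matrices $\Lambda_{e_l}$ costs a factor $(cn)^k$, which is harmless because $N\ge e^n$. Thus
$$
\int\prod_l\pi_{e_l}(\tau_l,\tau_l')\,(M_k-G^{\otimes k})\,d\tau'=0\qquad\text{for all integers }e_1,\dots,e_k\ge0.
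$$
By the Weierstrass theorem, the functions $\pi_e(\tau,\cdot)$ span a dense subspace of $L^1[0,1]$. Hence $M_k=G^{\otimes k}$ almost everywhere. By continuity, equality holds wherever $\tau_l\ne\tau_l'$ for all $l$.

**Step 4: self-consistency.** At each fixed order of (7), terms with coinciding summation indices, or with an index equal to $1$, contribute $O(1/N)$. By Step 3 and dominated convergence, the exponent can be replaced in the limit by $(\Xi G,g_0)-\frac12(\Xi G,G)$. For $P=1$, $g_0$ and $g_1$, the right side of (7) tends respectively to
$$
e^{\mathcal S(G)},\qquad e^{\mathcal S(G)}G[\Xi G],\qquad e^{\mathcal S(G)}G .
$$
Sites $0$ and $1$ are exchangeable on the left side, so $G=G[\Xi G]$. Finally, (8) gives $\mathcal S(G)\ge p^*$. ∎

## 4. Every solution can be broadened

The lower bound needs a kernel that decays in real time. We obtain the decay from the factor
$$
D(w)=\frac{1-\eta}{\cos\kappa(w-\frac12)}=\int e^{-\nu w}\varphi(\nu)\,d\nu,\qquad \varphi(\nu)=\frac{(1-\eta)\,e^{\nu/2}}{2\kappa\cosh(\pi\nu/2\kappa)},\tag{10}
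$$
where $0<\eta,\kappa<1$. It lies in $\mathcal C_1$, and $|D(w)|\le ce^{-\kappa|\operatorname{Im}w|}$ on the strip.

We show that every solution survives this broadening, provided we may add a small bath. Let $E$ be the closed real span of $\mathcal C$ in the norm $\|\cdot\|$.

**Lemma 5.** *If $G$ is a DMFT solution and $K=\Xi G$, then the cone $\mathcal C-\mathbb R_+K$ is dense in $E$.*

*Proof.* Write $\hat K(z)=\int(\omega-z)^{-1}\sigma_K(d\omega)$, and define $\hat G$ likewise.

**Step 1: causality of the self-energy.** We first prove the classical inequality
$$
\hat G(z)^*\,\operatorname{Im}\hat K(z)\,\hat G(z)\le\operatorname{Im}\hat G(z),\qquad\operatorname{Im}z>0,\tag{11}
$$
for any $K\in\mathcal C$ and $G=G[K]$. By approximation, assume the bath is finite.

Give the odd operators the inner product $\langle X|X'\rangle=\langle X^*X'+X'X^*\rangle$ in the impurity Gibbs state. Then $\mathcal L=[H,\cdot]$ is self-adjoint, and $\hat G^{ab}(z)=\langle\psi^a|(\mathcal L-z)^{-1}\psi^b\rangle$. Let $\mathcal B$ be the span of the $b_k$ and $b_k^*$. It is orthogonal to the $\psi^a$. With $\mathcal L_0=[H_{\rm bath},\cdot]$, we have $\hat K^{ab}(z)=\langle\chi^a|(\mathcal L_0-z)^{-1}\chi^b\rangle$ and
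$$
\mathcal L\zeta=\mathcal L_0\zeta+\mathrm i\sum_a\psi^a\langle\chi^a|\zeta\rangle\qquad(\zeta\in\mathcal B).
$$
For $f\in\mathbb C^m$, let $X=(\mathcal L-z)^{-1}\sum_af_a\psi^a$. The relations $\langle\zeta|(\mathcal L-z)X\rangle=0$ show that the projection of $X$ onto $\mathcal B$ is
$$
\mathrm i(\mathcal L_0-z)^{-1}\sum_a(\hat Gf)_a\chi^a.
$$
Its squared norm is at most $\|X\|^2$. This is (11).

**Step 2: no entire function is annihilated by $\sigma_G$.** Return to a DMFT solution. Let $\mathcal N$ be the space of entire functions $f:\mathbb C\to\mathbb C^m$ with $\sigma_G(d\omega)f(\omega)=0$. We claim that $\mathcal N=0$.

Let $f\in\mathcal N$. In integrals against $\sigma_G$ over a bounded interval, we may replace $f(z)$ by $f(z)-f(\omega)$. Hence $\tilde f=\hat Gf$ extends to an entire function, and $f(z)^*\operatorname{Im}\hat G(z)f(z)=O(\operatorname{Im}z)$ locally uniformly near $\mathbb R$. By (11), the same bound holds for $\tilde f^*\operatorname{Im}\hat K\,\tilde f$.

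Integrate this last bound over $\operatorname{Re}z$ in a bounded open interval and let $\operatorname{Im}z\downarrow0$. Fatou's lemma gives $\tilde f^*\sigma_K\tilde f=0$. Since $\sigma_K\ge J_1\sigma_GJ_1^{\mathsf T}$, it follows that $J_1^{\mathsf T}\tilde f\in\mathcal N$. So $\mathcal N$ is invariant under multiplication by $Q=J_1^{\mathsf T}\hat G$.

Suppose $\mathcal N\ne0$. Choose a maximal family $f_1,\dots,f_k\in\mathcal N$ that is linearly independent over the meromorphic functions, and put $F=f_1\wedge\dots\wedge f_k$. By maximality, $(\wedge^kQ)F=\lambda F$ off the real axis for some meromorphic function $\lambda$ on $\mathbb C$. For every $n$, the function
$$
\lambda^nF=Q^nf_1\wedge\dots\wedge Q^nf_k
$$
is entire. Therefore $\lambda$ has no poles.

Moreover $|\lambda(z)|\le\|Q(z)\|^k\le c|\operatorname{Im}z|^{-k}$. The sub-mean-value inequality for $|\lambda|^{1/(2k)}$ on unit discs shows that $\lambda$ is bounded. So $\lambda$ is constant, and the decay forces $\lambda=0$. But $Q(z)$ is invertible for $\operatorname{Im}z>0$, because $\sigma_G(\mathbb R)=2I$ implies $\operatorname{Im}\hat G(z)>0$. This contradiction proves the claim.

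**Step 3: duality.** If the lemma fails, there is a nonzero continuous functional $\ell$ on $E$ with $\ell\ge0$ on $\mathcal C$ and $\ell(K)=0$. Write $\ell(K')=\int\operatorname{tr}[K'(\tau)\xi(d\tau)]$ for a Hermitian matrix measure $\xi$. We may assume that the reflection $\tau\mapsto1-\tau$ sends $\xi$ to $\xi^{\mathsf T}$. Then
$$
\ell(K')=\int\frac{\operatorname{tr}[M(\omega)\sigma_{K'}(d\omega)]}{2\cosh(\omega/2)},\qquad M(\omega)=\int e^{\omega(1/2-\tau)}\xi(d\tau)=M(-\omega)^{\mathsf T}.
$$
Testing with $\sigma_{K'}=ff^*\delta_\omega+\bar ff^{\mathsf T}\delta_{-\omega}$ shows that $M(\omega)\ge0$ for real $\omega$. So $\ell(K)=0$ forces $\sigma_KM=0$. The columns of the entire function $J_1^{\mathsf T}M$ then lie in $\mathcal N$. Hence $M=0$ and $\ell=0$, a contradiction. ∎

**Lemma 6.** *Let $G_*$ be a DMFT solution and $K_*=\Xi G_*$. There are $K,x\in\mathcal C$ and $D$ of the form (10) such that*
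$$
K=x+D\,\Xi G[K],\tag{12}
$$
*with $\|K-K_*\|$, $\|x\|$ and $\|D-1\|$ arbitrarily small.*

*Proof.* Fix $\eta$. For $0<\delta\le1$, let $\mathcal C_\delta=\{K\in\mathcal C:\|K-K_*\|\le\delta\}$. On this set define
$$
y(K)=(1-\eta)(K_*-\Xi G[K])/\delta .
$$
By (4), all these elements lie in one compact subset of $E$, independent of $\delta$.

By Lemma 5, this compact set is covered by finitely many open balls of radius $1/2$ with centers $W_j\in\mathcal C-\mathbb R_+K_*$. A partition of unity gives a continuous map $\Pi$ into the convex hull of the $W_j$ with $\|\Pi(y)-y\|\le1/2$. For small $\delta$, every $\eta K_*+\delta W_j$ lies in $\mathcal C$. Hence so does
$$
x(K)=\eta K_*+\delta\,\Pi(y(K)).
$$

The map $\Psi(K)=x(K)+D\,\Xi G[K]$ takes values in $\mathcal C$, and
$$
\Psi(K)-K_*=\delta\,(\Pi(y)-y)+(D-1+\eta)\,\Xi G[K].
$$
For small $\kappa$ this has norm at most $\delta$. So $\Psi$ maps the closed convex set $\mathcal C_\delta$ continuously into itself, and its image is relatively compact by (4). Schauder's theorem gives a fixed point, which satisfies (12). As $\eta,\delta,\kappa\to0$ we have $K\to K_*$ and $D\to1$, and then (12) gives $x\to0$. ∎

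## 5. The lower bound

### Propagation of chaos

The next lemma uses the largest-time cancellation of the Keldysh formalism, and a hierarchy argument of the kind used for mean-field limits in [12]. We write $\|\cdot\|_1$ for the $L^1(\Gamma^2)$ norm with respect to arc length.

**Lemma 7.** *Let $K\in\mathcal C$ and $G=G[K]$. For each $N$, take a contour and a physical pair $(A,B)$, with $B=0$ whenever an argument is on the thermal branch. Suppose that*
$$
\|B\|_1\le L,\qquad\|A+B\,\Xi G-K\|_1\to0,
$$
*with $L$ independent of $N$. Then for each $k$,*
$$
\sup_P|\langle P\rangle_{A,B}-\langle P\rangle_{K,0}|\to0,
$$
*where $P$ ranges over products of entries of the $g_i$ that involve at most $k$ sites.*

*Proof.* For $s\in[t_0,t_1]$ put
$$
B_s=B\,\mathbf 1_{t,t'\le s},\qquad A_s=A+(B-B_s)\,\Xi G.
$$
Let $\langle P\rangle_s$ be the series (1) for $(A_s,B_s)$, divided by the value $\mathcal Z(1)$ for $(A,B)$. At $s=t_1$ this is $\langle P\rangle_{A,B}$. Let $S$ be the set of sites in $P$.

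*Cancellation.* Expand the series and fix a site $j\notin S$. Suppose that the largest time occurring at $j$ exceeds $s$. That point is then an integration variable of a one-site kernel. Move it between the forward and backward branches, keeping its time. Its contour order relative to every other point at site $j$ is unchanged. So the kernel and the trace are unchanged, while $dw$ changes sign. All such terms cancel.

It follows that
$$
\langle P\rangle_s=\Big\langle P\exp\sum_{i\in S}\big((B-B_s)\Xi G,g_i\big)\Big\rangle_{A,B_s}.
$$
The pair $(A,B_s)$ is physical, since it describes switching the hopping off at time $s$. By Lemma 3(a), $\langle1\rangle_s=1$ and $|\langle P\rangle_s|\le e^{ckL}$. Therefore
$$
\delta_k(s):=\sup_P|\langle P\rangle_s-\langle P\rangle_{K,0}|\le2e^{ckL}.
$$

*Initial value.* At $s=t_0$ the sites are independent, each with kernel $K+R$, where $R=A+B\,\Xi G-K$. Thus
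$$
\langle P\rangle_{t_0}=\frac{\langle Pe^{\sum_{i\in S}(R,g_i)}\rangle_{K,0}}{\langle e^{\sum_{i\in S}(R,g_i)}\rangle_{K,0}}.
$$
Since $\|R\|_1\to0$, Lemma 3(a) gives $\delta_k(t_0)\to0$.

*The hierarchy.* Differentiating in $s$ inserts
$$
\frac1N\sum_{i<j}(\partial_sB_s\,\Xi g_j,g_i)-\sum_i(\partial_sB_s\,\Xi G,g_i),
$$
where $\partial_sB_s$ is a measure on $\{\max(t,t')=s\}$.

The terms that involve no site of $S$ vanish. Indeed, by the cancellation above we may assume that their sites carry no time greater than $s$. The inserted point at time $s$ is then the latest one on those sites, and moving it between the branches cancels the term.

What remains is
$$
\frac1N\sum_{i\in S}\sum_{j\notin S}\big(\partial_sB_s\,\Xi(g_j-G),g_i\big),
$$
together with at most $2k^2$ terms that carry a factor $1/N$. For $i\in S$ and $j\notin S$ we have $\langle Pg_i(g_j-G)\rangle_{K,0}=0$. Hence $|\langle Pg_i(g_j-G)\rangle_s|\le2\delta_{k+1}(s)$, entry by entry. With $\ell(s)=\|B_s\|_1$, we obtain
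$$
\delta_k(s)\le\delta_k(s_0)+ck\int_{s_0}^s\delta_{k+1}\,d\ell+O_{k,L}(1/N).
$$

Suppose that $\delta_k(s_0)\to0$ for every $k$, and that $\ell(s)-\ell(s_0)\le\gamma$. Iterating $n$ times gives
$$
\limsup_N\delta_k(s)\le2\binom{k+n-1}{n}(c\gamma)^ne^{c(k+n)L}.
$$
This tends to zero as $n\to\infty$, provided $2c\gamma e^{cL}<1$. Since $\ell$ is continuous and at most $L$, a bounded number of such steps reaches $s=t_1$. ∎

### Switching on the hopping

**Proposition 8.** *Let $K,x,D$ be as in (12), and put $G=G[K]$. Then*
$$
\liminf_N\frac1N\log Z_N(x,D)\ge\log Z_{\rm imp}(K)-\tfrac12(D\,\Xi G,G),
$$
*where the pairing is over $[0,1]^2$.*

*Proof.* In this proof constants may depend on $K,x,D$. Fix a small $\epsilon\le\kappa/2$, and take $t_0=-N$ and $t_1=\epsilon^{-2}$. Define
$$
u(t)=\frac1{1+e^{\epsilon t}},\qquad v(t)=1-u(t),\qquad r(t)=\sqrt{2u(t)v(t)}.
$$
These functions satisfy the exact identity
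$$
u(t)u(t')+v(t)v(t')+r(t)r(t')\cosh\frac{\epsilon(t-t')}2=1.\tag{13}
$$
On the thermal branch, set $(u,v,r)=(u(t_0),0,0)$. With a prime denoting evaluation at the second argument, let
$$
A=x+\Big(uu'+rr'\cosh\frac{\epsilon(t-t')}2\Big)D\,\Xi G,\qquad B=vv'D .
$$

**The pair is physical.** Only the $rr'$ term needs an argument. Shifting the integration contour in (10) gives
$$
\cosh(\epsilon s/2)\,D(\mathrm is)=\int e^{-\mathrm i\nu s}\tilde\varphi(\nu)\,d\nu,\qquad \tilde\varphi(\nu)=\tfrac12\big[\varphi(\nu+\tfrac{\mathrm i\epsilon}2)+\varphi(\nu-\tfrac{\mathrm i\epsilon}2)\big].
$$
We have $|\varphi''(\nu+\mathrm iy)|\le c\varphi(\nu)$ for $|y|\le\kappa/2$. So $\tilde\varphi=(1+O(\epsilon^2))\varphi>0$, uniformly in $\nu$. Put
$$
e(\nu)=\log\frac{\tilde\varphi(\nu)}{\tilde\varphi(-\nu)},\qquad\theta(\nu)=\nu-e(\nu).
$$
Both functions are odd, and $\theta=O(\epsilon^2)$ uniformly. Consider the positive matrix measure
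$$
\frac{\sigma_{\Xi G}(d\omega)}{1+e^{-\omega}}\,\tilde\varphi(\nu)\,d\nu.
$$
Under $(\omega,\nu)\mapsto(-\omega,-\nu)$, it is transposed and multiplied by $e^{-\omega-e(\nu)}$. It therefore describes a thermal bath whose mode $(\omega,\nu)$ has energy $\omega+e(\nu)$. Its equilibrium kernel $\tilde K\in\mathcal C$ satisfies $\|\tilde K\|\le c$.

Multiply the coupling of this mode by $r(t)e^{\mathrm i\theta(\nu)t}$. By (2), the covariance becomes exactly the $rr'$ term of $A$. Discretizing the measures at fixed $N$ gives finite baths whose kernels converge uniformly. Since $\theta$ is bounded, so do $\dot A$ and $\dot B$. Thus Lemma 3(d) applies.

**Each site sees the kernel $K$.** By (12) and (13), $A+B\,\Xi G-K$ vanishes unless an argument is on the thermal branch. In that case it is bounded by $ce^{\epsilon t'}e^{-\kappa(t'-t_0)}$, where $t'$ is the time of the other argument. So its $L^1$ norm is $O(e^{-\epsilon N})$.

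For fixed $\epsilon$, the quantities $\|B\|_1$ and $\int dt\int_\Gamma(|\dot A|+|\dot B|)\,|dw'|$ are bounded in $N$. Lemma 7 therefore allows us to replace each $g_i$ by $G$ in (5), with an error $o(N)$.

**The work.** Let $f(w)=D(w)\,\Xi G(w)\cdot G(w)$. It is analytic in the strip and continuous on its closure. It satisfies $f(1-w)=f(w)$ and $|f(w)|\le ce^{-\kappa|\operatorname{Im}w|}$. The kernel $D\,\Xi G\cdot G$ equals $f$ evaluated at the later point of $\Gamma$ minus the earlier one; denote this kernel by $f(w,w')$. By Cauchy's theorem and the symmetry of $f$,
$$
\int_\Gamma f(w,w')\,dw'=\int_0^{w-\mathrm it_0}f+\int_0^{1-(w-\mathrm it_0)}f=\int_0^1f=2(D\,\Xi G,G)=:I.\tag{14}
$$

Up to $o(1)$, the right side of (5) divided by $N$ is
$$
\int_{t_0}^{t_1}dt\int_\Gamma\Big[\dot u\,u'+\tfrac12\dot v\,v'+\dot r\,r'\cosh\frac{\epsilon(t-t')}2\Big]f(\mathrm it,w')\,dw'+\mathcal E,\tag{15}
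$$
where $\mathcal E$ comes from differentiating the phases $e^{\mathrm i\theta t}$. Let $q$ be the Fourier transform of $\theta\tilde\varphi$. Plancherel's theorem gives $\|q\|_{L^2}=O(\epsilon^2)$. Hence
$$
|\mathcal E|\le c\iint r(t)r(t')|q(t-t')|\,dt\,dt'\le c\|r\|_{L^1}\|r\|_{L^2}\|q\|_{L^2}=O(\sqrt\epsilon).
$$

Each $a\in\{u,v,r\}$ has total variation at most $2$, and satisfies $|a(w')-a(t)|\le\epsilon|t-t'|+o(1)$ on $\Gamma$. Since $f$ decays exponentially, we may replace $a(w')$ by $a(t)$ and the $\cosh$ by $1$, at a total cost $O(\epsilon)+o(1)$. By (14), the expression (15) equals
$$
I\Big[\frac{u^2}2+\frac{v^2}4+\frac{r^2}2\Big]_{t_0}^{t_1}+O(\sqrt\epsilon)+o(1)=-\frac I4+O(\sqrt\epsilon)+o(1).
$$

**The endpoints.** Initially the sites are independent, so
$$
N^{-1}\log Z_{\rm in}=\log Z_{\rm imp}\big(x+u(t_0)^2D\,\Xi G\big)\longrightarrow\log Z_{\rm imp}(K).
$$
The final equilibrium pair is
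$$
\big(x+u(t_1)^2D\,\Xi G+r(t_1)^2\tilde K,\ v(t_1)^2D\big),
$$
which is within $O(\epsilon)$ of $(x,D)$. Combine (3) with (5), let $N\to\infty$, and then let $\epsilon\to0$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Lemma 6, Proposition 8 and (3) show that
$$
\liminf_NN^{-1}\log Z_N(0,1)\ge\mathcal S(G_*)
$$
for every DMFT solution $G_*$. Together with Proposition 4, this shows that the maximum is attained and equals $\lim_N N^{-1}\log\mathbb E\operatorname{Tr}e^{-H_N}$ for Gaussian $T$.

Let $F=\log\operatorname{Tr}e^{-H_N}$. In any state, the matrix $(\langle\psi_i^a\psi_j^b\rangle)$ is positive semidefinite and has the form $I+\mathrm iX$, with $X$ real and antisymmetric. So $\|X\|\le1$, and $\sum_{i<j,\alpha}\langle V_{ij}^\alpha\rangle^2\le cN$. Thus $F$ is a $c$-Lipschitz function of the standard Gaussians $\sqrt N\,T_{ij}^\alpha$. As in [9, 13], Gaussian concentration gives
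$$
0\le\log\mathbb Ee^F-\mathbb EF\le c.
$$

For general $T$, Duhamel's formula and Hölder's inequality bound the partial derivatives of $F$ of orders one to three by a constant. Lindeberg replacement of the $T_{ij}$ by Gaussians therefore changes $\mathbb EF$ by at most
$$
c\sum_{i<j}\big(\mathbb E|T_{ij}|^3+N^{-3/2}\big)=o(N).
$$
The Efron–Stein inequality gives $\operatorname{Var}F=O(N)$. This proves convergence in $L^2$.

For the statement on observables, let $p(s)$ be the limiting pressure with $h+sO$ in place of $h$. It is convex. Fix a point $s$ at which it is differentiable, and run the proof of Proposition 4 there. The resulting solution $G_s$ is a maximizer.

The auxiliary bath tends to zero, so (3) and convexity give $\langle O_1\rangle_N\to-p'(s)$ along the chosen sequence. Step 3 of that proof is unchanged if we insert one extra factor $O$, at time $0$ on a further site. Comparing $P=O_0$ with $P=O_1$ in (7) then gives
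$$
p'(s)=-\langle O\rangle_{\Xi G_s},
$$
where the impurity has Hamiltonian $h+sO$.

Let $s\to0$ from either side through such points. The $G_s$ are uniformly Lipschitz by Lemma 3(c). By continuity of the impurity series and of $p$, their limit points are maximizers at $s=0$. So each one-sided derivative of $p$ at $0$ equals $-\langle O\rangle_{\Xi G}$ for some maximizer $G$. Under the hypothesis these derivatives agree. Convexity then gives convergence in probability of the derivatives of $F/N$, which is the claim. ∎

**Proof of Corollary 2.** With our choice of $J$, the operator $V_{ij}$ equals $-\beta t_*\sum_\sigma(c_{i\sigma}^*c_{j\sigma}+\text{h.c.})$. Let $(a_{ij})$ be the adjacency matrix, and put
$$
T_{ij}=\frac{a_{ij}-d/N}{\sqrt{d(1-d/N)}}\qquad(i\ne j).
$$
These variables are centered with variance $1/N$, and $\sum_{i<j}\mathbb E|T_{ij}|^3=O(N/\sqrt d)$. So Theorem 1 applies to them.

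The difference between the two hopping matrices is
$$
\frac a{\sqrt d}-T=\frac{\sqrt d}N(\mathbf 1\mathbf 1^{\mathsf T}-I)+\big(\sqrt{1-d/N}-1\big)T .
$$
Its expected trace norm is $O(\sqrt d+d)=o(N)$, since that of $T$ is at most $N$. The norm of a quadratic fermion operator is at most a constant times the trace norm of its matrix. Hence $\mathbb E\|\beta H^{\rm Hub}-H_N\|=o(N)$, and the free energy converges as claimed. The free energy and the ground-state energy per site differ by at most $\beta^{-1}\log4$, which gives the zero-temperature statement.

For the bipartite graph, label the two sides $A_1,\dots,A_N$ and $B_1,\dots,B_N$. Treat $(A_i,B_i)$ as one site with $m=8$, and normalize per pair. The edges $A_iB_i$ contribute expected norm $O(\sqrt d)$ and can be dropped. Take
$$
J_1=\frac1{\sqrt2}\begin{pmatrix}0&J\\J&0\end{pmatrix},\qquad J_2=\frac1{\sqrt2}\begin{pmatrix}0&J\\-J&0\end{pmatrix}.
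$$
Let $T^1_{ij}$ and $T_{ij}^2$ be $2^{-1/2}$ times the sum and difference of the normalized variables for the edges $A_iB_j$ and $B_iA_j$. Then
$$
\Xi G=\operatorname{diag}(JG_{BB}J^{\mathsf T},\,JG_{AA}J^{\mathsf T}),
$$
which gives the two-sublattice DMFT equations. The rest of the argument is unchanged. ∎
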